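\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Tran}{\mathrm{Tran}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\geo}{\mathrm{geo}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
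\newcommand{\hg}{\widehat{\mathfrak{g}}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{hyp}[thm]{Hypothesis}
\numberwithin{equation}{section}

\begin{document}

\title[Arthur packets from tempered endoscopy]{On local Arthur packets for $p$-adic reductive groups and the Kazhdan--Lusztig conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We reduce the existence of local Arthur packets to the tempered case, for every quasi-split $p$-adic group and its pure inner forms. We assume a tempered local Langlands correspondence that satisfies the endoscopic character identities and whose infinitesimal parameters respect parabolic induction. We prove that any such correspondence satisfies the $p$-adic Kazhdan--Lusztig conjecture. We also prove, unconditionally, that Arthur's element $s_\psi$ acts on microlocal stalks by the sign of Adams, Barbasch and Vogan. The two results give packets satisfying Arthur's character identities for all Arthur parameters. The Aubert--Zelevinsky involution exchanges the two copies of $\SL_2$ and twists the labels by an explicit determinant.
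\end{abstract}

\maketitle

\section{Introduction}

The discrete automorphic spectrum of a reductive group is expected to be assembled from local Arthur packets (\cite{Art89}). For classical groups, Arthur (\cite{Art13}) and Mok (\cite{Mok15}) constructed these packets by twisted endoscopy for general linear groups. Over a $p$-adic field, their construction goes from tempered to anti-tempered packets by duality, and then to all packets by a global argument. Liu, Lo and Shahidi (\cite{LLS24}, see also \cite{AGIKMS24}) corrected the signs in the first step. They proposed to use that step to define anti-tempered packets for other groups, subject to two sign identities (\cite[\S 5.4]{LLS24}). This raises the question of how much of Arthur's local conjecture follows from its tempered case. We show that stability, positivity and the endoscopic character identities all follow, for every parameter and with no restriction on the type of the group.

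Let $F$ be a finite extension of $\Q_p$, and let $G$ be a quasi-split connected reductive group over $F$ with a Whittaker datum. A local Arthur parameter is an admissible homomorphism
\[ \psi: W_F\times \SL_2^D(\BC)\times\SL_2^A(\BC)\to {}^LG \]
that is bounded on $W_F$. Let $S_\psi$ be its centralizer in $\widehat G$, and put $\cS_\psi=\pi_0(S_\psi)$ and $s_\psi=\psi(1,1,-1)$. Let $\phi_\psi$ be the associated $L$-parameter, and let $\widehat\psi(w,x,y)=\psi(w,y,x)$. Writing $S_a$ for the $a$-dimensional irreducible representation of $\SL_2$, define
\begin{equation}\label{eq epsilon}
\fm_\psi=\bigoplus_{a\equiv b \bmod 2}\Hom_{W_F\times\SL_2\times\SL_2}(1\boxtimes S_a\boxtimes S_b,\ \hg),\qquad
\delta_\psi(s)=\det(s\mid \fm_\psi).
\end{equation}
The representation $\fm_\psi$ of $S_\psi$ is orthogonal, so $\delta_\psi$ is a quadratic character of $\cS_\psi$.

Our assumption, stated precisely in Hypothesis \ref{hyp}, is a tempered local Langlands correspondence $(\phi,\rho)\mapsto\pi(\phi,\rho)$ with two properties. It satisfies the endoscopic character identities, and its infinitesimal parameters are compatible with parabolic induction. Below, $\Tran$ denotes endoscopic transfer to all pure inner forms of $G$, multiplied by the Kottwitz signs.

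\begin{thm}\label{thm main}
Assume Hypothesis \ref{hyp}. To each local Arthur parameter $\psi$ of $G$, or of an endoscopic group, one can attach a stable virtual character $\eta_\psi$. To each irreducible representation $\pi$ of a pure inner form one can attach a finite-dimensional representation $\rho_\psi(\pi)$ of $\cS_\psi$, zero for all but finitely many $\pi$. These have the following properties.
\begin{enumerate}
\item[(a)] If $s\in S_\psi$ is semisimple and $(G',\psi')$ corresponds to $(\psi,s)$, then
\[ \Tran_{G'}^G(\eta_{\psi'})=\sum_\pi \tr\big(s_\psi s\mid\rho_\psi(\pi)\big)\,\pi. \]
\item[(b)] The representation $\rho_\psi(\pi(\phi_\psi,\rho))$ is the pullback of $\rho$ to $\cS_\psi$.
\item[(c)] If $\widehat\pi$ is the Aubert--Zelevinsky dual of $\pi$, then
$\rho_{\widehat\psi}(\widehat\pi)\cong\rho_\psi(\pi)\otimes\delta_\psi$.
\end{enumerate}
\end{thm}

The packet $\Pi_\psi$ is the set of $\pi$ with $\rho_\psi(\pi)\ne0$. Part (a) is the statement of \cite[Conjecture 5.1(b)]{LLS24}, for a general group. Part (c) establishes the behavior of packets under duality predicted by Hiraga (\cite{Hir04}). For classical groups and tempered $\psi$ it gives the corrected form of Arthur's lemma found in \cite{LLS24}.

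The definition of the packets is the microlocal one of \cite{ABV92,Vog93,CFMMX22}. Two things were missing for it to give Theorem \ref{thm main}. The first is the $p$-adic Kazhdan--Lusztig conjecture (\cite[\S 8]{Vog93}). Let $I(\phi,\rho)$ be the standard module of $\pi(\phi,\rho)$. Let $\cI(\phi,\rho)$ be the intersection complex on the Vogan variety, and let $x_\phi$ be the point of that variety defined by $\phi$ (see \S\ref{sec parameters}).

\begin{thm}\label{thm KL}
Assume Hypothesis \ref{hyp}. For any two enhanced parameters with the same infinitesimal parameter,
\[ [I(\phi,\rho):\pi(\phi',\rho')]=\sum_i\big[H^i(\cI(\phi',\rho')_{x_\phi}):\rho\big]. \]
\end{thm}

The second concerns signs. The microlocal character identities involve the sign $(-1)^{\dim C'-\dim C_\psi}$, where $C'$ and $C_\psi$ are the orbits of the parameter of $\pi$ and of $\phi_\psi$. Arthur's identities involve the action of $s_\psi$ instead. The next theorem needs no hypothesis.

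\begin{thm}\label{thm sign}
Let $\psi$ be a local Arthur parameter, and let $\cI$ be the intersection complex of an equivariant local system on an orbit $C'$ in its Vogan variety. Then $s_\psi$ acts on the microlocal stalk $\rho_\psi(\cI)$ by the scalar $(-1)^{\dim C'-\dim C_\psi}$.
\end{thm}

Let us compare these statements with earlier work. Building on Lusztig (\cite{Lus95a}) and on \cite{AMS18b}, Solleveld (\cite{SolKL}) proved the Kazhdan--Lusztig conjecture for correspondences that come with suitable isomorphisms of Hecke algebras. These include the correspondences for unipotent representations and for classical groups. In Theorem \ref{thm KL} no such isomorphism is given. For general groups, the conjecture is a standing hypothesis in the work of Ciubotaru and Okada (\cite{CO26}) and of Cunningham, Hazeltine, Liu, Lo, Ray and Xu (\cite{CHLLRX26}); see also \cite{LR26}. Under that hypothesis, \cite{CHLLRX26} proves the microlocal form of the endoscopic identities. Under a twisted version, it identifies microlocal packets with Arthur's packets for classical groups, and Theorem \ref{thm sign} for those groups follows from the comparison. We know of no earlier proof of Theorem \ref{thm sign} in general. For unipotent representations, duality is related to the Fourier transform in \cite{EM97,AO26}. Packets for $G_2$ are constructed in \cite{Tak26}.

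We do not prove new cases of Hypothesis \ref{hyp}. We also do not address the unitarity of the packets, or twisted endoscopy.

The proof has three main steps.
\begin{enumerate}
\item (Proposition \ref{prop Jacquet}) The correspondence commutes with Jacquet functors. Endoscopy and induction reduce this to the stable character of a discrete packet. An error there would move all the multiplicities in one direction, while Clifford theory shows that the sum of their squares is correct.
\item (Lemma \ref{lem twisted} and \S\ref{sec proof KL}) Both sides are governed by twisted graded Hecke algebras, and the first step matches their roots and parameters. We do not match their cocycles. Instead we show that the decomposition matrix, twisted by an element $\gamma$ of the $R$-group, depends only on the fixed space of $\gamma$.
\item (Proposition \ref{prop Tate}) The Milnor fibre that computes $\rho_\psi$ is the fixed locus of a torus in a Milnor fibre on a Slodowy slice. Hyperk\"ahler rotation shows that the latter has cohomology of Hodge--Tate type on each nilpotent orbit. A weight argument turns this into Theorem \ref{thm sign}.
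\end{enumerate}

The paper is arranged as follows. In \S\ref{sec groups} and \S\ref{sec parameters} we set up the two sides of the correspondence. In \S\ref{sec construction} we construct the packets, granting Theorems \ref{thm KL} and \ref{thm sign}, and give two examples. In \S\ref{sec Hecke} we prove what we need about graded Hecke algebras. Theorems \ref{thm KL} and \ref{thm sign} are proved in \S\ref{sec KL} and \S\ref{sec sign}. In \S\ref{sec AZ} we prove Theorem \ref{thm main}(c).

\section{Groups and virtual characters}\label{sec groups}

For $z\in H^1(F,G)$, let $G_z$ be the corresponding pure inner form. Let $R(G)$ be the direct sum over $z$ of the complexified Grothendieck groups of finite length representations of $G_z(F)$. We identify representations with their characters. Let $Q$ be a parabolic subgroup with Levi subgroup $M$. Write $A_M$ for the maximal split central torus of $M$, and identify $\fa_M^*=X^*(A_M)\otimes\R$ with the group of positive unramified characters of $M(F)$. The map $H^1(F,M)\to H^1(F,G)$ is injective, so normalized induction and Jacquet functors give
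\[ i_M:R(M)\to R(G),\qquad r_Q:R(G)\to R(M). \]
Here $r_Q$ is zero on the summands for which $z$ does not come from $M$.

Let $(G',\mathcal G',s)$ be an endoscopic datum, with $\mathcal G'\subseteq{}^LG$. If $\mathcal G'$ is not an $L$-group, we replace $G'$ by a $z$-extension, choose the embedding of $\mathcal G'$ so that it preserves boundedness, and omit this from the notation. For a stable virtual character $\eta$ of $G'(F)$, the $z$-component of $\Tran_{G'}^G(\eta)\in R(G)$ is $e(G_z)$ times the transfer of $\eta$. The transfer factors are normalized by the Whittaker datum and $z$, as in \cite{Kal11}. When $\Tran$ is applied to an element of $R(G')$, we mean its component on the quasi-split group.

Transfer commutes with parabolic induction and with positive unramified twists. To describe its relation with $r_Q$, let $\cP_Q$ be the variety of $\widehat G$-conjugates of ${}^LQ$. The fixed locus of $s$ in $\cP_Q$ is a finite union of $\widehat{G'}$-orbits, each a flag variety of $\widehat{G'}$. A $\mathcal G'$-stable orbit $c$ determines a standard parabolic subgroup $Q_c$ of $G'$. Its Levi subgroup $M_c$ is an endoscopic group of $M$, attached to the image of $s$ in the Levi quotient. Jacquet functors preserve stability, and
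\begin{equation}\label{eq Hiraga}
r_Q\circ\Tran_{G'}^G=\sum_c\Tran_{M_c}^M\circ\, r_{Q_c}.
\end{equation}
See \cite{Hir04} and \cite[Appendix C]{Xu17}, where the orbits $c$ appear as double cosets in the Weyl group.

Finally, a virtual character of $G(F)$ that vanishes on the regular elliptic set is a linear combination of properly induced characters (\cite{Kaz86,Dat00}). By \cite[\S5]{BDK86}, there are constants $c_Q$ such that all such virtual characters are killed by
\begin{equation}\label{eq BDK}
\mathcal A=1+\sum_{Q\ne G}c_Q\, i_M r_Q.
\end{equation}

\section{Parameters, sheaves, and the tempered correspondence}\label{sec parameters}

\subsection{Vogan varieties}
We write an $L$-parameter as a pair $\phi=(\lambda,x)$. Here $\lambda:W_F\to{}^LG$ is the infinitesimal parameter, and $x=x_\phi$ lies in
\[ V=V_\lambda=\{x\in\hg\mid \Ad(\lambda(w))x=|w|x\ \text{ for all } w\in W_F\}. \]
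The centralizer $H=H_\lambda$ of $\lambda$ in $\widehat G$ has finitely many orbits on $V$. There is a unique decomposition $\lambda(w)=\lambda_0(w)|w|^{h/2}$, where $\lambda_0$ is bounded and $h$ is a hyperbolic element in the Lie algebra $\fj$ of $J=Z_{\widehat G}(\lambda_0)$. If $\fj(k)$ denotes the $k$-eigenspace of $h$, then
\[ H=Z_J(h),\qquad \fh=\fj(0),\qquad V=\fj(2). \]
We identify $V^*$ with $\fj(-2)$ by the Killing form $(\cdot,\cdot)$ of $\hg$. If $\phi$ is essentially tempered, then $Hx$ is the open orbit. Thus there is at most one essentially tempered parameter with a given $\lambda$.

An enhancement of $\phi$ is an irreducible representation $\rho$ of $\cS_\phi=\pi_0(S_\phi)=\pi_0(Z_H(x))$. Let $\cK(G)$ be the complex vector space with a basis $[\phi,\rho]$ indexed by the classes of enhanced parameters. For semisimple $s\in Z_H(x)$, put
\[ E(\lambda,x,s)=E(\phi,s)=\sum_\rho\tr\rho(s)\,[\phi,\rho],\qquad E(\phi)=E(\phi,1). \]
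Let $\cK(G)_\lambda$ be the span of the $[\phi,\rho]$ with infinitesimal parameter $\lambda$. It is dual to the Grothendieck group of $H$-equivariant constructible complexes on $V$, by
\[ \langle E(\lambda,x,s),\cF\rangle=\tr(s\mid\cF_x). \]
Traces on complexes are alternating sums. Let $\cI(\phi,\rho)$ be the intersection complex whose restriction to $Hx$ is the local system of $\rho$, placed in degree $0$. Its odd cohomology sheaves vanish (\cite{Lus95b}). Let $\pi^{\geo}(\phi,\rho)\in\cK(G)$ be the basis dual to the $\cI(\phi,\rho)$. If $\phi$ is essentially tempered, then $\pi^\geo(\phi,\rho)=[\phi,\rho]$.

Define $i_M:\cK(M)\to\cK(G)$ by $E(\phi,s)\mapsto E(\phi,s)$. Let $\lambda_M$ be an infinitesimal parameter of $M$ with image $\lambda$. Let $\fq$ be the Lie algebra of $\widehat Q$. Lusztig's induction $\Ind_Q$ pulls a complex back from $V_{\lambda_M}$ to $V\cap\fq$ and pushes it forward along
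\begin{equation}\label{eq induction}
H\times_{H\cap\widehat Q}(V\cap\fq)\to V.
\end{equation}
Define $r_Q:\cK(G)\to\cK(M)$ so that its $\lambda_M$-component is the transpose of $\Ind_Q$. The classes $\lambda_M$ above $\lambda$ index the $H$-orbits on the fixed locus $\cP_Q^\lambda$. Hence the Lefschetz fixed point formula gives
\begin{equation}\label{eq rQ}
r_QE(\lambda,x,s)=\int_{y\in\cP_Q^{\lambda,x,s}}E(\lambda_y,x_y,s_y)\,d\chi.
\end{equation}
The integral is taken with respect to the Euler characteristic, over the parabolic subgroups that contain $\lambda(W_F)$, $\exp x$ and $s$. The subscript $y$ denotes projection to the Levi quotient. The maps $r_Q$ are transitive, and they preserve the span of the elements $E(\phi)$.

\subsection{The hypothesis}
Consider $G$ and all groups obtained from it by repeatedly passing to Levi subgroups and endoscopic groups. For each of them, suppose that we have a bijection $(\phi,\rho)\mapsto\pi(\phi,\rho)$ from tempered enhanced parameters to irreducible tempered representations of the pure inner forms. As usual, we require that the restriction of $\rho$ to $Z(\widehat G)^{W_F}$ determine the inner form through the Kottwitz isomorphism. We also require that the bijection for a Levi subgroup be equivariant for its relative Weyl group.

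The Langlands classification extends the bijection to all enhanced parameters (\cite{SZ18}). Write $\lambda_\pi$ for the infinitesimal parameter of $\pi$, and define a linear isomorphism
\[ \Phi:\cK(G)\to R(G),\qquad [\phi,\rho]\mapsto I(\phi,\rho). \]

\begin{hyp}\label{hyp}
Bijections as above are given, and the following hold for each of the groups.
\begin{enumerate}
\item[(H1)] For tempered $\phi$, the component of $\Phi E(\phi)$ on the quasi-split group is stable. If $s\in S_\phi$ is semisimple and $(G',\phi')$ corresponds to $(\phi,s)$, then
\[ \Phi E(\phi,s)=\Tran_{G'}^G\,\Phi E(\phi'). \]
\item[(H2)] If $\sigma$ is irreducible and $\pi$ is a subquotient of $i_M\sigma$, then $\lambda_\pi$ is conjugate to the composite of $\lambda_\sigma$ with ${}^LM\subseteq{}^LG$.
\end{enumerate}
\end{hyp}

Condition (H2) is the compatibility formulated in \cite{Vog93,Hai14}. It holds whenever $\lambda_\pi$ is the Fargues--Scholze parameter of $\pi$ (\cite{FS21}). Theorem \ref{thm KL} is equivalent to the equalities $\Phi\pi^\geo(\phi,\rho)=\pi(\phi,\rho)$.

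\begin{lemma}\label{lem standard}
Condition \textup{(H1)} holds for all $L$-parameters, and $\Phi\circ i_M=i_M\circ\Phi$.
\end{lemma}

\begin{proof}
Write $\phi$ as a twist of a tempered parameter of a Levi subgroup $M$ by a regular $\nu\in\fa_M^*$. Then $S_\phi\subseteq\widehat M$, and the Langlands data of $\phi'$ live on the centralizer of $\nu$ in $\widehat{G'}$. The first assertion follows by twisting and inducing (H1) for $M$.

Now let $M$ be arbitrary, and let $(\phi,s)$ be a pair for $M$. Multiplying $s$ by an element of the identity component of $Z(\widehat M)^{W_F}$ does not change $E(\phi,s)$, for $M$ or for $G$. So we may assume $Z_{\widehat G}(s)^\circ\subseteq\widehat M$. Then $\Tran_{G'}^G=i_M\circ\Tran_{G'}^M$, and the second assertion follows from the first.
\end{proof}

\section{Construction of local Arthur packets}\label{sec construction}

\subsection{Microlocal stalks}\label{sec stalks}
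Let $\psi$ be a local Arthur parameter, and let $(e_1,h_1,f_1)$ and $(e_2,h_2,f_2)$ be the commuting triples given by $\SL_2^D$ and $\SL_2^A$. Then $\phi_\psi=(\lambda,e_1)$, with $\lambda_0=\psi|_{W_F}$ and $h=h_1+h_2$. Put $C_\psi=He_1$ and
\[ N=e_1+(\fj^{f_1}\cap V),\qquad \xi(v)=(f_2,v),\qquad N_1=\{v\in N\mid\xi(v)=1\}. \]
The affine space $N$ is a normal slice to $C_\psi$ at $e_1$. The torus $t^{h_2}\in H$ contracts it to $e_1$, and $\xi$ has weight $2$ for this action. In particular, $N$ is transversal to all orbits, and we stratify it by its intersections with them. The group $S_\psi$ acts on the pair $(N,N_1)$.

\begin{lemma}\label{lem Morse}
The function $\xi$ has no stratified critical point on $N\setminus\{e_1\}$. If $\cI$ is the intersection complex of an equivariant local system on an orbit $C'$, then $H^i(N,N_1;\cI)=0$ unless $i=\dim C'-\dim C_\psi$.
\end{lemma}

\begin{proof}
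This is known (see \cite[\S6]{CFMMX22}), and we recall the argument. The conormal space of $C_\psi$ at $e_1$ is $\fj^{e_1}\cap\fj(-2)$. On the vectors of $\fj^{e_1}$ with $h_1$-weight $a\geq0$, the element $f_2$ maps $h_2$-weight $-a$ onto $h_2$-weight $-a-2$. So the conormal space equals $[\fh^{e_1},f_2]$. Hence $(e_1,f_2)$ has an open orbit in the conormal bundle of $C_\psi$, and it lies in the closure of no other conormal bundle. This gives the first assertion near $e_1$, and then everywhere by contraction. By contraction again, $(N,N_1)$ computes the normal Morse group at this generic covector. For a perverse sheaf on $N$, that group is concentrated in degree $0$ (\cite{Sch03}).
\end{proof}

Let $\rho_\psi(\cI)$ be the group $H^i(N,N_1;\cI)$ for $i=\dim C'-\dim C_\psi$. It is a representation of $\cS_\psi$. Put $\rho_\psi(\pi(\phi,\rho))=\rho_\psi(\cI(\phi,\rho))$ if $\phi$ has infinitesimal parameter $\lambda$, and put $\rho_\psi(\pi(\phi,\rho))=0$ otherwise. For semisimple $s\in S_\psi$, define
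\begin{equation}\label{eq T}
T_{\psi,s}=E(\lambda,e_1,s)-\int_{v\in N_1^s}E(\lambda,v,s)\,d\chi\ \in\ \cK(G),\qquad T_\psi=T_{\psi,1}.
\end{equation}
Let $\eta_\psi$ be the component of $\Phi T_\psi$ on $G(F)$.

\subsection{Proof of Theorem \ref{thm main}(a) and (b)}
We follow the fixed point method of \cite{ABV92}. The virtual character $\eta_\psi$ is stable by Lemma \ref{lem standard}. Let $(G',\psi')$ correspond to $(\psi,s)$. The slice attached to $\psi'$ is $N^s$. The Killing forms of $\hg$ and $\hg'$ differ by positive scalars on the simple factors of $\hg'$. These scalars are removed by a torus of $\widehat{G'}$ that commutes with $\lambda$, namely the one generated by the components of $h_2$ in the $W_F$-orbits of simple factors. So we may use $N_1^s$ to compute $T_{\psi'}$. Applying Lemma \ref{lem standard} to each term gives
\begin{equation}\label{eq transfer T}
\Tran_{G'}^G(\eta_{\psi'})=\Phi T_{\psi,s}.
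\end{equation}

We have $R\Gamma(N,\cF)=\cF_{e_1}$ for every equivariant complex $\cF$. Hence the Lefschetz formula gives
\[ \langle T_{\psi,s},\cF\rangle=\tr(s\mid R\Gamma(N,N_1;\cF)). \]
By Lemma \ref{lem Morse} and Theorem \ref{thm sign}, it follows that
\[ T_{\psi,s}=\sum_{(\phi,\rho)}\tr\big(s_\psi s\mid\rho_\psi(\cI(\phi,\rho))\big)\,\pi^\geo(\phi,\rho). \]
Applying $\Phi$ and Theorem \ref{thm KL} proves (a). For (b), note that $\cI(\phi_\psi,\rho)|_N$ is the skyscraper sheaf at $e_1$ with stalk $\rho$. \qed

\subsection{Two examples}
Let $G=\SL_2$ and $\psi=\chi\oplus\chi\oplus1$, where $\chi$ is a non-trivial quadratic character. Then $S_\psi=\mathrm O_2(\BC)$ and $\fm_\psi=\mathfrak{so}_2$, so $\delta_\psi$ is non-trivial. Theorem \ref{thm main}(c) says that duality exchanges the two members of the packet. This is the phenomenon observed in \cite[\S4.1]{LLS24}.

Let $G=\SO_5$ and $\psi=(1\boxtimes S_2\boxtimes S_1)\oplus(1\boxtimes S_1\boxtimes S_2)$. Then $H=\GL_2$, the space $V$ consists of symmetric $2\times2$ matrices, and $N=\{\mathrm{diag}(1,t)\}$. We have $S_\psi=\{\pm1\}^2$ and $s_\psi=(1,-1)$. The packet of the split group consists of $\pi(\phi_\psi,1)$ and the tempered representation attached to the non-trivial local system on the open orbit. For the latter, $\rho_\psi$ is the character $(a,b)\mapsto ab$, in degree $1$. So $s_\psi$ acts by $-1$, in accordance with Theorem \ref{thm sign}. The character $\delta_\psi$ is also $(a,b)\mapsto ab$, so duality exchanges the two members.

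\section{Graded Hecke algebras}\label{sec Hecke}

\subsection{Twisted characters}
Let $W^\circ$ be a Weyl group acting on a Euclidean space $\fa$, and let $\Delta$ be a set of simple roots, regarded as linear forms on $\fa$. The graded Hecke algebra $\HH^\circ=\BC[\fa]\otimes\BC[W^\circ]$ has the relations
\[ p\,s_\alpha-s_\alpha\, s_\alpha(p)=\frac{p-s_\alpha(p)}{\alpha}\qquad(\alpha\in\Delta,\ p\in\BC[\fa]). \]
All our parameters are positive, and we have absorbed them by rescaling the roots. Let $\Gamma$ be a finite group of isometries of $\fa$ preserving $\Delta$, and let $\natural$ be a $2$-cocycle on $\Gamma$. Put $W=W^\circ\rtimes\Gamma$ and $\HH=\HH^\circ\rtimes\BC[\Gamma,\natural]$, and write $T_\gamma$ for the basis of $\BC[\Gamma,\natural]$. Let $K(\HH)$ be the complexified Grothendieck group of finite-dimensional modules with weights in $\fa$. We write $X_\nu$ for the generalized $\nu$-weight space of $X$.

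A module is tempered if its weights lie in the closed cone spanned by the simple coroots. For antidominant $\nu$, let $\HH_\nu$ be the subalgebra generated by $\BC[\fa]$ and the stabilizer of $\nu$ in $W$. A standard module is one of the form $\HH\otimes_{\HH_\nu}(\tau\otimes\nu)$, with $\tau$ irreducible and tempered. We use the following parts of the Langlands classification (\cite{Eve96,SolSub}).
\begin{itemize}
\item Every irreducible $\delta$ is the unique irreducible quotient of a unique standard module $I(\delta)$. Write $\nu(\delta)$ for the corresponding $\nu$. The remaining composition factors $\delta'$ of $I(\delta)$ satisfy $|\nu(\delta')|<|\nu(\delta)|$.
\item The datum $\tau\otimes\nu$ occurs exactly once in $\delta|_{\HH_\nu}$. It does not occur in any other irreducible $\delta'$ with $|\nu(\delta')|\le|\nu|$.
\end{itemize}
Let $\Lambda$ be the linear automorphism of $K(\HH)$ with $\Lambda I(\delta)=\delta$. For $\gamma\in\Gamma$ and a module $X$, define a function on the fixed space $\fa^\gamma$ by
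\[ \theta_\gamma(X)(\nu)=\tr(T_\gamma\mid X_\nu). \]

\begin{lemma}\label{lem twisted}\
\begin{enumerate}
\item[(a)] If $u\in K(\HH)$ and $\theta_\gamma(u)=0$ for all $\gamma\in\Gamma$, then $u=0$.
\item[(b)] Let $\fb=\fa^\gamma$. There are a space $\mathcal E_\fb$ of functions on $\fb$ and an operator $\Lambda_\fb$ on it, depending only on $(\fa,\Delta,\fb)$, such that $\theta_\gamma$ takes values in $\mathcal E_\fb$ and $\theta_\gamma\circ\Lambda=\Lambda_\fb\circ\theta_\gamma$.
\item[(c)] For $\nu\in\fa$, the sum of $(\dim X_\nu)^2$ over the irreducible tempered $\HH$-modules $X$ is independent of $\natural$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\gamma$. For each $\gamma$-stable irreducible $\HH^\circ$-module $\delta$, choose an intertwining operator for $\gamma$, and lift it to $I(\delta)$. This defines $\theta_\gamma(\delta)$ and $\theta_\gamma(I(\delta))$, up to a common non-zero scalar.

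We first show that the functions $\theta_\gamma(\delta)$ are linearly independent, by induction on $|\Delta|$. (For $\gamma=1$, compare \cite{EM97}.) Suppose that $\sum a_\delta\theta_\gamma(\delta)=0$ is a non-trivial relation. We may assume that all the $\delta$ have the same central character. Choose $\delta$ with $a_\delta\ne0$ and $|\nu(\delta)|$ maximal, and put $\nu=\nu(\delta)$.

Suppose that $\nu$ is not $W^\circ$-invariant. Then $\HH^\circ_\nu$ is a proper $\gamma$-stable subalgebra. Restrict the relation to it, and expand in the twisted characters of its irreducible modules, which are independent by induction. The Langlands datum of $\delta$ is $\gamma$-stable. It occurs once in $\delta$ and in no other term, so $a_\delta=0$, a contradiction.

Thus the weights of every term lie in the sum of $\fa^{W^\circ}$ and the cone of simple coroots. The Iwahori--Matsumoto involution, given by $s_\alpha\mapsto-s_\alpha$ and $p(\nu)\mapsto p(-\nu)$, commutes with $\gamma$ and negates weights. Applying the same argument to the transformed relation, we find that all the weights are $W^\circ$-invariant. The principal series at a $W^\circ$-invariant weight is irreducible (\cite{KR02}), so the relation has one term. On that module the natural intertwining operator permutes the basis $W^\circ$, with trace $|(W^\circ)^\gamma|\ne0$. This contradiction proves the independence.

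By Clifford theory, the irreducible $\HH$-modules are induced from modules $\delta\otimes U$. Here $\delta$ is an irreducible $\HH^\circ$-module, and $U$ is an irreducible module over a twisted group algebra of the stabilizer $\Gamma_\delta$. So $u\in K(\HH)$ is given by one virtual module $U_\delta$ for each orbit of $\delta$'s. Up to a non-zero scalar, the coefficient of $\theta_\gamma(\delta)$ in $\theta_\gamma(u)$ is the trace of $\gamma$ on $U_\delta$. This proves (a). Since $\sum_U(\dim U)^2=|\Gamma_\delta|$, the sum in (c) equals
\[ \sum_{\mathfrak o}\frac{|\Gamma|}{|\mathfrak o|}\Big(\sum_{\delta\in\mathfrak o}\dim\delta_\nu\Big)^2, \]
where $\mathfrak o$ runs over the $\Gamma$-orbits of irreducible tempered $\HH^\circ$-modules. This proves (c).

For (b), let $\mathcal E_\gamma$ be the span of the $\theta_\gamma(\delta)$. By triangularity, the $\theta_\gamma(I(\delta))$ form another basis. Define $\Lambda_\gamma$ by $\theta_\gamma(I(\delta))\mapsto\theta_\gamma(\delta)$. A standard $\HH$-module $X$ restricts to $\HH^\circ$ as $\bigoplus_\delta I(\delta)\otimes U_\delta$, where $\delta$ runs over one $\Gamma$-orbit. Within that orbit, the only homomorphisms between the $I(\delta)$ are the scalar endomorphisms. Hence $T_\gamma$ permutes the summands, and it acts on a stable summand by a tensor product of operators. The quotient $\bigoplus_\delta\delta\otimes U_\delta$ is semisimple over $\HH$, so it is the Langlands quotient of $X$. Taking traces gives $\theta_\gamma(\Lambda X)=\Lambda_\gamma\theta_\gamma(X)$.

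It remains to compare $\gamma$ with another isometry $\gamma'$ of finite order that preserves $\Delta$ and has fixed space $\fb$. The algebra $\HH^\circ$ is the tensor product of $\BC[\fa^{W^\circ}]$ and the algebra on the span of the coroots. On the first factor, only the fixed space of $\gamma$ enters the definitions. So we may assume that the coroots span $\fa$.

Two simple roots lie in one $\gamma$-orbit exactly when they agree on $\fb$. Hence $\gamma$ and $\gamma'$ have the same orbits on $\Delta$. Let $\Delta_1$ be a connected component of the Coxeter graph, lying in an orbit of $d$ components. Then $\gamma^d$ and $\gamma'^d$ have the same orbits on $\Delta_1$. Either they agree on $\Delta_1$, or they are inverse trialities of $D_4$. In both cases there is an automorphism $\kappa_1$ of $\Delta_1$ that preserves each orbit and satisfies $\kappa_1\gamma^d=\gamma'^d\kappa_1$. Put $\kappa=\gamma'^i\kappa_1\gamma^{-i}$ on $\gamma^i\Delta_1$, and do this for each orbit of components. We obtain an automorphism $\kappa$ of $\HH^\circ$ that conjugates $\gamma$ to $\gamma'$ and is the identity on $\fb$. Therefore $(\mathcal E_\gamma,\Lambda_\gamma)=(\mathcal E_{\gamma'},\Lambda_{\gamma'})$.
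\end{proof}

\subsection{The algebras on the two sides}
Let $K$ stand for either $R$ or $\cK$. In $\cK$, we call the $\pi^\geo(\phi,\rho)$ irreducible and the $[\phi,\rho]$ standard, and we call them tempered when $\phi$ is. An irreducible element is cuspidal if it is killed by $r_Q$ for all proper $Q$. Let $L$ be a Levi subgroup and let $\sigma\in K(L)$ be tempered and cuspidal. Write $K(G)_\sigma$ for the span of the irreducible constituents of the $i_L(\sigma\otimes\nu)$, for $\nu\in\fa=\fa_L^*$. The following proposition collects known results, and does not use Hypothesis \ref{hyp}.

\begin{prop}\label{prop Hecke}
We have $K(G)=\bigoplus K(G)_\sigma$, over the conjugacy classes of pairs $(L,\sigma)$. To each pair, and a parabolic subgroup $P$ with Levi subgroup $L$, is attached an algebra $\HH$ on $\fa$ as above. Its group $W$ is the stabilizer of $\sigma$ in $N_G(L)/L$, its positive roots are determined by $P$, and the following hold.
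\begin{enumerate}
\item[(a)] There is an isomorphism $K(G)_\sigma\cong K(\HH)$ that matches the irreducible, the tempered and the standard elements.
\item[(b)] For $M\supseteq L$, the roots attached to $K(M)_\sigma$ are those that vanish on $\fa_M^*$. Suppose that the chamber of $Q$ in $\fa_M^*$ consists of dominant points. Then the algebra $\HH_M$ is a parabolic subalgebra of $\HH$, the map $i_M$ is induction, and the component of $r_Q$ in $K(M)_\sigma$ is restriction. Twisting by $\fa_M^*$ corresponds to translating the weights.
\end{enumerate}
Moreover, $\pi^\geo(\phi,1)$ is cuspidal if and only if $\phi$ is discrete and $x_\phi=0$.
\end{prop}

\begin{proof}
For $K=R$, see \cite[Theorems B and C]{Sol22} and \cite{SolSub}. There $\HH$ is obtained by localizing, along $\sigma\otimes\fa$, the endomorphism algebra of a progenerator induced from $L$. The roots are those whose Harish-Chandra $\mu$-function vanishes at $\sigma$. In (b) we do not require $Q\supseteq P$, for the following reason. The subgroup $Q$ contains some $P'$ that defines the same positive roots. The standard intertwining operator between the two inductions is regular and invertible along $\sigma\otimes\fa$, so it identifies the localized algebras and their parabolic subalgebras. It multiplies $T_\gamma$ by an invertible function, which is constant on $\fa^\gamma$ because a power of $T_\gamma$ is scalar.

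For $K=\cK$, apply the generalized Springer correspondence of \cite{AMS18a} to the possibly disconnected group $J$. This gives the decomposition. It also gives the last assertion, since a trivial local system is cuspidal only on a torus. The algebra and (a) are given by \cite{Lus95a,AMS18b,SolKL,SolSub}. In this description, the irreducible modules are the multiplicity spaces of the simple perverse sheaves in the sum of the complexes induced from the cuspidal sheaves of the $\sigma\otimes\nu$. We normalize the action so that the summand indexed by $\nu$ has weight $\nu$. The subalgebra $\HH_M$ acts through the functor $\Ind_Q$ (\cite{SolNil}). Hence the multiplicities in a restriction to $\HH_M$ are the total multiplicities in the complexes $\Ind_Q\cI$. These complexes are sums of even shifts of the $\cI(\phi,\rho)$, because the complexes induced from cuspidal sheaves have no odd cohomology (\cite{Lus95a,Lus95b}). So restriction is the transpose of $\Ind_Q$, which is $r_Q$.
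\end{proof}

The multiplicity matrix is unitriangular for only one bijection between standard and irreducible elements. So $\Lambda$ sends $I(\phi,\rho)$ to $\pi(\phi,\rho)$ on one side, and $[\phi,\rho]$ to $\pi^\geo(\phi,\rho)$ on the other.

We can also read the rescaled roots from Jacquet modules. Let $L$ be a maximal proper Levi subgroup of $M$. From the representation theory in rank one we get the following.
\begin{enumerate}
\item[(R)] The algebra $\HH_M$ has a root $\alpha$ if and only if some tempered irreducible element of $K(M)$ has a constituent $\sigma\otimes\nu$ with $\nu\ne0$ in its Jacquet module. In that case $\nu$ is the point on the coroot line with $\alpha(\nu)=1$.
\end{enumerate}

\section{Proof of Theorem \ref{thm KL}}\label{sec KL}

\subsection{Stable characters without Jacquet modules}
Call $\phi$ supercuspidal if it is discrete and $x_\phi=0$.

\begin{lemma}\label{lem detect}
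Let $u=\sum c_\phi E(\phi)$, and suppose that $r_Qu=0$ for all proper $Q$. Then $c_\phi=0$ unless $\phi$ is supercuspidal.
\end{lemma}

\begin{proof}
We may fix $\lambda$ and assume $u\neq0$. Among the $\phi=(\lambda,x)$ with $c_\phi\ne0$, choose one whose orbit has minimal dimension. Let $h_x\in\fh$ be the neutral element of a graded triple through $x$.

Suppose that $\phi$ is not essentially tempered. Then the non-positive eigenspaces of $h-h_x$ define a proper parabolic subgroup ${}^LQ$ containing $\lambda(W_F)$. The space $V\cap\fq$ is the sum of the $h_x$-weight spaces of weight at least $2$ in $V$. So \eqref{eq induction} is the Jacobson--Morozov resolution of $\overline{Hx}$. It follows that $\langle u,\Ind_Q\BC\rangle=c_\phi$, which contradicts $r_Qu=0$.

Hence $\phi$ is essentially tempered. Its orbit is open, so $u=c_\phi E(\phi)$. Now $E(\phi)$ is a positive combination of irreducible elements, one of which is $\pi^\geo(\phi,1)$. By Proposition \ref{prop Hecke}, $r_Q$ preserves positivity. So $\pi^\geo(\phi,1)$ is cuspidal, and $\phi$ is supercuspidal.
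\end{proof}

\begin{lemma}\label{lem stable}
Suppose that $\Phi$ commutes with all Jacquet maps of a group $M$. Let $d$ be a stable virtual character of $M(F)$ whose proper Jacquet modules vanish. Then $d$ is a linear combination of the components on $M(F)$ of the $\Phi E(\phi)$, with $\phi$ supercuspidal.
\end{lemma}

\begin{proof}
We take components on $M(F)$ throughout. This loses nothing on the span of the $E(\phi)$, since $[\phi,1]$ occurs in $E(\phi)$.

If $\phi$ is not discrete, every component of $S_\phi$ contains a semisimple element that is not central in $\widehat M$. So we can write $d=d_0+d_1$. Here $d_0$ is a combination of $\Phi E(\phi)$ with $\phi$ discrete, and $d_1$ is a combination of $\Phi E(\phi,s)$ with $s$ not central.

By Lemma \ref{lem standard}, each term of $d_1$ is a transfer from a proper endoscopic group. For an elliptic maximal torus $T$, a non-central element of $\widehat T^{W_F}$ gives a non-trivial character of the kernel of $H^1(F,T)\to H^1(F,M)$. Therefore $d_1$ sums to zero over the conjugacy classes in each strongly regular elliptic stable class. Since $d_1=d-d_0$ is stable, it vanishes on the regular elliptic set.

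With $\mathcal A$ as in \eqref{eq BDK}, we obtain $d=\mathcal Ad=\mathcal Ad_0$. The map $\Phi$ commutes with induction and with Jacquet maps, so $d$ is a combination of the $\Phi E(\phi)$. Now apply Lemma \ref{lem detect}.
\end{proof}

\subsection{Jacquet modules}

\begin{prop}\label{prop Jacquet}
Under Hypothesis \ref{hyp}, we have $r_Q\circ\Phi=\Phi\circ r_Q$ for all $Q$.
\end{prop}

\begin{proof}
We use induction on the dimension of the derived group of $G$.

\emph{Step 1.} Let $(G',\phi')$ correspond to $(\phi,s)$, with $s$ not central. The variety $\cP_Q^{\lambda,x,s}$ is the disjoint union of the varieties $\cP_{Q_c}^{\lambda,x}$ for $G'$, with $c$ as in \eqref{eq Hiraga}. Combining \eqref{eq Hiraga}, the induction hypothesis for $G'$, \eqref{eq rQ} and Lemma \ref{lem standard}, we get
\[ r_Q\Phi E(\phi,s)=\sum_c\Tran_{M_c}^M\Phi\, r_{Q_c}E(\phi')=\int_{\cP_Q^{\lambda,x,s}}\Phi E(\lambda_y,x_y,s_y)\,d\chi=\Phi r_QE(\phi,s). \]
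As in the proof of Lemma \ref{lem stable}, this covers every $E(\phi,s)$ with $\phi$ not discrete. A central $s$ acts by a scalar on each pure inner form. The same computation with $s=1$ reduces the assertion for $E(\phi)$ to its component on the quasi-split group.

\emph{Step 2.} Let $\phi$ be discrete; after a twist we may assume it is tempered. Let $d_Q$ be the component on $M(F)$ of $r_Q\Phi E(\phi)-\Phi r_QE(\phi)$. It is stable. Suppose that some $d_Q$ is non-zero. Choose $P$ minimal with $d_P\ne0$, and let $L\neq G$ be its Levi subgroup. By transitivity and the induction hypothesis for $L$, all proper Jacquet modules of $d_P$ vanish. By Lemma \ref{lem stable}, there is a supercuspidal parameter $\phi_L$ such that $\pi(\phi_L,1)$ occurs in $d_P$. Write $\pi(\phi_L,1)=\sigma\otimes\nu$ with $\sigma$ tempered. By the induction hypothesis, $\sigma$ is cuspidal on both sides.

Let $\rho$ run over the irreducible representations of the finite group $S_\phi/Z(\widehat G)^{W_F}$. Let $m(\rho)$ and $m'(\rho)$ be the multiplicities of $\sigma\otimes\nu$ in $r_P\pi(\phi,\rho)$ and in $r_P[\phi,\rho]$. They are non-negative integers. By Step 1 and Fourier inversion on this finite group,
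\begin{equation}\label{eq shift}
m(\rho)-m'(\rho)=c\dim\rho,\qquad\text{with } c\ne0 \text{ independent of }\rho.
\end{equation}

\emph{Step 3.} Let $\HH$ and $\HH'$ be the algebras of $R(G)_\sigma$ and $\cK(G)_\sigma$. We claim that they differ at most in their cocycles. They have the same group $W$, by the equivariance of the correspondence for $L$. If $L$ is not a maximal proper Levi subgroup, they have the same rescaled roots by (R) and the induction hypothesis.

Suppose that $L$ is maximal. On either side, there is a root if and only if $W\ne1$ and $i_L\sigma$ is irreducible. This condition is the same on both sides, because $\Phi$ commutes with $i_L$ and matches the tempered irreducible elements. Suppose that it holds, and let $\nu_1$ and $\nu_1'$ be the points given by (R) for $\HH$ and $\HH'$. Both $\lambda_\sigma\otimes\nu_1$ and $\lambda_\sigma\otimes\nu_1'$ are infinitesimal parameters of tempered $L$-parameters of $G$. For the first this follows from (H2), and for the second from the definition of $r_P$.

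So both $2\nu_1$ and $2\nu_1'$ are neutral elements of non-zero triples in the centralizer $\fj$ of $\lambda_\sigma$. Here we identify $\fa_\BC$ with the Lie algebra of $Z(\widehat L)^{W_F}$. Since $\phi_L$ is supercuspidal, this is a Cartan subalgebra of $\fj$, and $\fj$ has semisimple rank one. Hence $2\nu_1$ and $2\nu_1'$ both equal its positive coroot. This proves the claim.

\emph{Step 4.} Consider a tempered representation whose Jacquet module along $P$ contains $\sigma\otimes\nu$. By (H2), it has the same infinitesimal parameter as $\phi$, so it is one of the $\pi(\phi,\rho)$. The corresponding statement in $\cK(G)$ is clear. Thus Proposition \ref{prop Hecke}, Step 3 and Lemma \ref{lem twisted}(c) give
\[ \sum_\rho m(\rho)^2=\sum_\rho m'(\rho)^2. \]
By \eqref{eq shift}, either $m(\rho)>m'(\rho)\geq0$ for every $\rho$, or $m'(\rho)>m(\rho)\geq0$ for every $\rho$. This is a contradiction, so all the $d_Q$ vanish.
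\end{proof}

\subsection{Proof of Theorem \ref{thm KL}}\label{sec proof KL}
By Proposition \ref{prop Jacquet}, $\Phi$ matches the tempered cuspidal elements of all Levi subgroups. A standard element has a single cuspidal support, which can be read from its Jacquet modules. So $\Phi$ preserves cuspidal supports, and it maps $\cK(G)_\sigma$ onto $R(G)_\sigma$. By (R) and the equivariance of the correspondence, the algebras $\HH'$ and $\HH$ of these spaces have the same $(\fa,\Delta,\Gamma)$. We mark the objects attached to $\HH'$ with a prime. We must show that $\Phi\Lambda'=\Lambda\Phi$.

Let $\gamma\in\Gamma$ and $\fb=\fa^\gamma$. The fixed space of a Weyl group element is an intersection of root hyperplanes, so $\fb=\fa_M^*$ for a Levi subgroup $M\supseteq L$. Since $\gamma$ preserves $\Delta$, the space $\fb$ contains strictly dominant points. So we can choose $Q$ as in Proposition \ref{prop Hecke}(b), and
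\[ \HH_M=\BC[\fa]\rtimes\BC[\Gamma_M,\natural], \]
where $\Gamma_M\subseteq\Gamma$ is the pointwise stabilizer of $\fb$.

Let $K_0\subseteq R(M)$ be the span of the constituents of $i_L\sigma$. It is the Grothendieck group of $\BC[\Gamma_M,\natural]$. Its properly induced elements are spanned by the modules induced from the groups $\Gamma_{M_1}$, for $L\subseteq M_1\subsetneq M$. The union of these groups is the set of elements of $\Gamma_M$ whose fixed space is larger than $\fb$. Therefore the forms $\tr T_{\gamma_1}$ with $\fa^{\gamma_1}=\fb$ span the annihilator of the properly induced elements of $K_0$. The same holds for $K_0'\subseteq\cK(M)$. Since $\Phi$ commutes with induction, there are constants $c_{\gamma_1}$ with
\begin{equation}\label{eq elliptic}
(\tr T_\gamma)\circ\Phi=\sum_{\fa^{\gamma_1}=\fb}c_{\gamma_1}\tr T'_{\gamma_1}\qquad\text{on }K_0'.
\end{equation}

For $\nu\in\fb$, the value $\theta_\gamma(u)(\nu)$ is obtained as follows: take the part of $r_Qu$ with cuspidal support $\sigma\otimes\nu$, twist it by $-\nu$, and apply $\tr T_\gamma$. The first two operations commute with $\Phi$. So \eqref{eq elliptic} gives $\theta_\gamma\Phi=\sum c_{\gamma_1}\theta'_{\gamma_1}$. By Lemma \ref{lem twisted}(b),
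\[ \theta_\gamma\Phi\Lambda'=\sum c_{\gamma_1}\Lambda_\fb\theta'_{\gamma_1}=\Lambda_\fb\theta_\gamma\Phi=\theta_\gamma\Lambda\Phi. \]
This holds for all $\gamma$, so $\Phi\Lambda'=\Lambda\Phi$ by Lemma \ref{lem twisted}(a). \qed

\section{Proof of Theorem \ref{thm sign}}\label{sec sign}

We keep the notation of \S\ref{sec stalks}. Since $s_\psi\in H^\circ$, we may replace $J$ and $H$ by their identity components. If $e_2=0$, then $N$ is a point and the theorem is clear, so we assume $e_2\ne0$. Weights are taken in the sense of mixed Hodge modules (\cite{Sai90}). Equivariant local systems on orbits have finite monodromy, and we give them weight $0$.

\subsection{Hyperk\"ahler rotation}
Let $\Sigma=e_1+\fj^{f_1}$ be the Slodowy slice, so that $N=\Sigma\cap V$. Choose a maximal compact subgroup of $J$ containing $\psi(\SU(2)\times\SU(2))$.

\begin{thm}[{\cite{Kro90}}, see also {\cite{Bie97}}]\label{thm Kronheimer}
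Let $\cO\subseteq\fj$ be a nilpotent orbit. Then $\cO\cap\Sigma$ has a hyperk\"ahler structure $(I_a,\omega_a)_{a=1,2,3}$ with the following properties. The structure $I_1$ is the natural complex structure, and $\omega_2+i\omega_3$ is a non-zero multiple of the Kirillov--Kostant form. The compact centralizer of $(e_1,h_1,f_1)$ preserves the hyperk\"ahler structure. There is a commuting isometric action of $\SU(2)$ that rotates the complex structures through $\SO(3)$. The circle fixing $I_1$ acts by $v\mapsto t^2\Ad(t^{-h_1})v$.
\end{thm}

Here $\cO\cap\Sigma$ is realized as a space of solutions of Nahm's equations, with a pole whose residue is the first triple. The centralizer acts by conjugation. The group $\SU(2)$ rotates the three components of a solution, and then conjugates to restore the residue.

It is a familiar fact that rotating the complex structures restricts Hodge types (\cite{GS96,Hit00}). The difficulty in the next proposition is that the Milnor fibre is not invariant under the rotations.

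\begin{prop}\label{prop Tate}
Let $X$ be the inverse image of $\cO\cap\Sigma$ in the universal cover of $\cO$, and let $Y=\{x\in X\mid\xi(x)=1\}$. Then the mixed Hodge structures on $H^*(Y)$ and $H^*_c(Y)$ have only types $(p,p)$.
\end{prop}

\begin{proof}
Write $\SU(2)_R$ for the rotating group and $\SU(2)_A$ for the compact form of $\SL_2^A$. Both actions lift to the finite cover $X$. Since $\SU(2)_A$ is semisimple, it has a unique equivariant hyperk\"ahler moment map. In an orthonormal basis of its Lie algebra, this is a real $3\times3$ matrix $\mu=(\mu_{ia})$, whose $a$-th column $\mu_a$ is the moment map for $\omega_a$. By uniqueness,
\[ \mu((k,r)x)=k\,\mu(x)\,r^{-1},\qquad (k,r)\in\SU(2)_A\times\SU(2)_R, \]
where $k$ and $r$ act through $\SO(3)$ on the right side. The vector $\beta=\mu_2+i\mu_3\in\BC^3$ is a non-zero multiple of the projection to $\mathfrak{sl}_2^A$.

Take the first basis vector along $\pm ih_2$. Choose the other two so that $\beta_2-i\beta_3$ is a positive multiple of $\xi$. Then $\operatorname{Re}\xi$ is a positive multiple of $\mu_{22}+\mu_{33}$. For real $t$, the flow $\exp(th_2)$ fixes $\beta_1$ and multiplies $\beta_2\mp i\beta_3$ by $e^{\pm2t}$. It is the gradient flow of a multiple of $\mu_{11}$. Choose the sign of the first basis vector so that $\mu_{11}$ is non-decreasing along it.

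Let $\mathcal B$ be the set of real symmetric $3\times 3$ matrices for which the sum of any two eigenvalues is positive. For such a matrix, the sum of any two diagonal entries is positive. Hence
\[ B:=\mu^{-1}(\mathcal B)\ \subseteq\ U:=\{x\in X\mid\operatorname{Re}\xi(x)>0\}. \]
By homogeneity, the inclusion $Y\subseteq U$ is a homotopy equivalence. We claim that $H_*(B)\to H_*(U)$ is surjective.

For a real $3\times3$ matrix $m$ with singular values $\sigma_1\ge\sigma_2\ge\sigma_3$, put $g(m)=\sigma_2+\sgn(\det m)\sigma_3$. This is a Lipschitz function of $m$. If $g(m)>0$, the singular value decomposition gives a unique $k(m)\in\SO(3)$ with $k(m)m\in\mathcal B$. It is the unique maximum of $k\mapsto\tr(km)$, so it depends continuously on $m$.

Take a compact subset of $Y$, and move it by $\exp(th_2)$ for a long time. It stays in $U$. Let $u_1,u_2,u_3$ be the standard basis of $\R^3$. At the end of the motion we have, uniformly on the compact set,
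\[ \mu_2=Ru_2+O(1),\qquad\mu_3=Ru_3+O(1),\qquad\mu_{11}\ge-O(1), \]
with $R$ as large as we wish. For $0\le\tau\le1$, let $m_\tau$ be the matrix with columns $\tau\mu_1,\mu_2,\mu_3$. It is within $O(1)$ of a matrix with columns $v,Ru_2,Ru_3$, where $v_1\ge0$. The latter has non-negative determinant and $\sigma_2\ge R$. Hence $g(m_\tau)>0$ when $R$ is large. Also $k(m_0)$ is close to $1$, because $m_0/R$ is close to $\mathrm{diag}(0,1,1)\in\mathcal B$.

Now move each point by $\SU(2)_A$, first along the short path from $1$ to $k(m_0)$, and then along the lift of the path $k(m_\tau)$. The first motion stays in $U$. During the second, the last two columns of the moment map are those of $k(m_\tau)m_\tau\in\mathcal B$. So this motion also stays in $U$, and it ends in $B$. This proves the claim.

The set $B$ is stable under the connected group $\SU(2)\subseteq\SU(2)_A\times\SU(2)_R$ that acts on $\mu$ by conjugation. Let $w$ be an element of this group above $\mathrm{diag}(-1,1,-1)$. Then $w$ is antiholomorphic for $I_1$, and $\xi\circ w=\overline\xi$. So $w$ preserves $U$ and $Y$. It acts trivially on $H_*(B)$ by connectedness. By the claim, it acts trivially on $H_*(U)=H_*(Y)$.

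We check that $w$ is conjugate-algebraic. Let $\overline X$ be the normalization of $\overline\cO\cap\Sigma$ in $X$. It is affine, its components are contracted by the action $t^2\Ad(t^{-h_1})$, and $\overline X\setminus X$ has codimension at least $2$. Conjugation by $w$ inverts the circle fixing $I_1$. So if $p$ is a homogeneous regular function, then $\overline{p\circ w}$ is holomorphic and homogeneous. It extends to $\overline X$, and is therefore regular.

Consequently, $w^*$ preserves the weight filtration on $H^*(Y,\BC)$ and carries the Hodge filtration to its complex conjugate. Since $w^*=1$, only types $(p,p)$ occur. Finally, $Y$ is smooth by homogeneity, so Poincar\'e duality gives the assertion for $H^*_c(Y)$.
\end{proof}

\subsection{Counting odd weights}
For a variety $Z$ with an action of $s_\psi$, and an equivariant mixed complex $\cF$ on it, put
\[ o(Z,\cF)=\sum_i\ \sum_{k\text{ odd}}(-1)^i\tr\big(s_\psi\mid\mathrm{gr}^W_kH^i_c(Z,\cF)\big). \]
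This is additive in $Z$ and in $\cF$. Define a linear form $o$ on the Grothendieck group of $H$-equivariant constructible sheaves on $V$ as follows. For a local system $\cL$ on an orbit $C$, extended by zero, put $o(\cL)=o(N_1\cap C,\cL)$.

\begin{lemma}\label{lem vanish}
The form $o$ vanishes on the restriction to $V$ of any $J$-equivariant constructible complex on the nilpotent cone of $\fj$.
\end{lemma}

\begin{proof}
It suffices to treat a local system $\cL$ on a nilpotent orbit $\cO$. The action $t^2\Ad(t^{-h})$ of $\Gm$ preserves $\Sigma$ and $\xi$, and commutes with $s_\psi$. It lifts to the variety $Y$ of Proposition \ref{prop Tate}. The fixed locus $Y^{\Gm}$ is the inverse image of $N_1\cap\cO$. The complement is a union of $\Gm$-fibrations up to finite quotients. So its class in the Grothendieck group of Hodge structures, equivariant for $s_\psi$ and the covering group, is divisible by $[\Q(-1)]-1$. Such a class contributes nothing to $o$. Taking isotypic parts for the covering group, we get
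\[ o(N_1\cap\cO,\cL)=o(\cO\cap\Sigma\cap\xi^{-1}(1),\cL). \]
The right side is zero by Proposition \ref{prop Tate}.
\end{proof}

\begin{lemma}\label{lem positive}
Let $\cI$ be the intersection complex of an equivariant local system on $C'$, and let $\cI^\vee$ be that of the dual local system. Put $n=\dim C'-\dim C_\psi$. Then $o(\cI^\vee)$ is the dimension of the $(-1)^{n+1}$-eigenspace of $s_\psi$ on $\rho_\psi(\cI)$.
\end{lemma}

\begin{proof}
If $e_1\notin\overline{C'}$, both numbers are zero. They are also zero if $C'=C_\psi$, because $s_\psi$ lies in the torus $t^{h_2}$, which fixes $e_1$. So we assume that $e_1\in\overline{C'}$ and $n>0$.

Every orbit has a contracting slice, so the $i$-th cohomology sheaves of $\cI$ and $\cI^\vee$ are pointwise pure of weight $i$. They vanish for odd $i$. Hence $o(\cI^\vee)=o(N_1,\cI^\vee)$. By Lemma \ref{lem Morse}, $N_1$ is transversal to the strata. So Verdier duality gives
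\[ o(\cI^\vee)=\sum_i\ \sum_{k\text{ odd}}(-1)^i\tr\big(s_\psi\mid\mathrm{gr}^W_kH^i(N_1,\cI)\big). \]
The groups $H^i(N,\cI)=H^i(\cI_{e_1})$ have even weights, and they vanish for $i\geq n$. By Lemma \ref{lem Morse}, the map $H^i(N,\cI)\to H^i(N_1,\cI)$ is an isomorphism for $i\ne n-1$. For $i=n-1$, it is injective with cokernel $\rho_\psi(\cI)$. Write $\rho^\pm$ for the eigenspaces of $s_\psi$ on this cokernel. We claim that $\rho^+$ is pure of weight $n$ and $\rho^-$ is pure of weight $n-1$.

The complex $\cI$ descends to a pure complex on the weighted projective stack $\mathbf P=[(N\setminus\{e_1\})/\Gm]$, where $\Gm$ acts by $t^{h_2}$. The divisor $\mathbf D=\{\xi=0\}$ is smooth and transversal to the strata, by Lemma \ref{lem Morse}. Its complement is $[N_1/\{\pm1\}]$, with $-1$ acting as $s_\psi$. The sign local system on this complement has monodromy $-1$ around $\mathbf D$. So the twist of $\cI$ by it extends cleanly to $\mathbf P$, and $H^i(N_1,\cI)^-$ is pure of weight $i$.

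For the other eigenspace, we have the Gysin sequence
\[ H^{n-1}(\mathbf P,\cI)\to H^{n-1}(N_1,\cI)^+\to H^{n-2}(\mathbf D,\cI)(-1). \]
The last term is pure of weight $n$. The first map factors through $H^{n-1}(N\setminus\{e_1\},\cI)$. This equals $H^{n-1}(N,\cI)$, since the costalk of $\cI|_N$ at $e_1$ lies in degrees greater than $n$. Thus $\rho^+$ is pure of weight $n$, and the claim is proved.

It follows that $o(\cI^\vee)=\dim\rho^+$ if $n$ is odd. If $n$ is even, then $o(\cI^\vee)=-\tr(s_\psi\mid\rho^-)=\dim\rho^-$.
\end{proof}

\subsection{Proof of Theorem \ref{thm sign}}
Take a cuspidal local system on a nilpotent orbit $\cO_L$ of a Levi subgroup of $J$. Let $\mathbf K$ be its direct image with compact supports along the generalized Springer map $J\times_P(\cO_L+\mathfrak u)\to\fj$, where $\mathfrak u$ is the nilradical of the Lie algebra of $P$. The action $t^2\Ad(t^{-h})$ lifts to the source and fixes $V$ pointwise. Let $\mathbf K_h$ be the direct image to $V$ from its fixed locus.

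By torus localization in each fibre, $\mathbf K|_V$ and $\mathbf K_h$ have the same class in the Grothendieck group. So $o(\mathbf K_h)=0$ by Lemma \ref{lem vanish}. By \cite{Lus95a,Lus95b}, $\mathbf K_h$ is a direct sum of even shifts of complexes $\cI$, and every simple $\cI$ occurs for some cuspidal datum. By Lemma \ref{lem positive}, $o$ is non-negative on each summand. Hence $o(\cI)=0$ for all $\cI$. Applying Lemma \ref{lem positive} once more, we see that $s_\psi$ acts on $\rho_\psi(\cI)$ by $(-1)^n$. \qed

\section{Aubert--Zelevinsky involution of local Arthur packets}\label{sec AZ}

We normalize the duality operator as
\[ D=\sum_Q(-1)^{\dim A_M}\,i_Mr_Q, \]
where $Q$ runs over the standard parabolic subgroups. By \cite{Aub95}, we have $r_Q\circ D=D\circ r_{\overline Q}$, and $D\pi=(-1)^{\dim A_L}\widehat\pi$ if the cuspidal support of $\pi$ lies on $L$. With this normalization, \cite[Theorem 1.5]{Hir04} says that $D$ commutes with $\Tran$. For a $z$-extension, we omit the added central torus from $\dim A_M$ and from $\fm_\psi$; this changes both by the same amount. By Lemma \ref{lem standard} and Proposition \ref{prop Jacquet}, the same formula defines an operator $D$ on $\cK(G)$ that is compatible with $\Phi$.

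\begin{prop}\label{prop dual}
Assume Hypothesis \ref{hyp}. Then $DT_\psi=(-1)^{\dim\fm_\psi}\,T_{\widehat\psi}$.
\end{prop}

\begin{proof}
Both sides are combinations of the $E(\phi)$. If their difference is non-zero, apply Lemma \ref{lem detect} to a minimal non-zero Jacquet module of it. This shows that it suffices to compare the coefficients of $E(\phi_L)$ after applying $r_P$, for all $P$ and all supercuspidal parameters $\phi_L=(\lambda,0)$ of the Levi subgroup $L$ of $P$.

In this situation, $J\cap\widehat L$ has a maximal torus of $H^\circ$ as its identity component. So $\dim A_L=\rank\fh$ and $V=(V\cap\fp)\oplus(V\cap\overline\fp)$. For a combination $u$ of the $E(\phi)$, the coefficient of $E(\phi_L)$ in $r_Pu$ is $\langle u,\Ind_P\BC\rangle$. Its coefficient in $r_PDu$ is therefore $(-1)^{\rank\fh}\langle u,\Ind_{\overline P}\BC\rangle$.

By the proof of Lemma \ref{lem Morse}, $(-1)^{\dim C_\psi}\langle T_\psi,\cF\rangle$ is the multiplicity of the characteristic cycle of $\cF$ at $(e_1,f_2)$. The Fourier transform preserves characteristic cycles (\cite{Bry86}). The annihilator of $V\cap\overline\fp$ is $V^*\cap\overline\fp$. So the Fourier transform takes the class of $\Ind_{\overline P}\BC$ to $(-1)^{\dim V}$ times the class of the analogous complex on $V^*$.

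Now apply complex conjugation with respect to a maximal compact subgroup of $J$ containing $\psi(\SU(2)\times\SU(2))$. It maps $V^*$ to $V$, exchanges $e_i$ and $-f_i$, and preserves multiplicities in characteristic cycles. Up to $H^\circ$-conjugacy, it also exchanges $\fj\cap\overline\fp$ and $\fj\cap\fp$. We obtain
\[ \langle T_\psi,\Ind_{\overline P}\BC\rangle=(-1)^{\dim V+\dim C_\psi+\dim C_{\widehat\psi}}\langle T_{\widehat\psi},\Ind_P\BC\rangle. \]
Since $\rank\fh\equiv\dim\fh\bmod 2$, this gives $DT_\psi=(-1)^\ell T_{\widehat\psi}$, where
\[ \ell=\dim\fh+\dim V+\operatorname{codim}C_\psi+\operatorname{codim}C_{\widehat\psi}. \]

A summand $S_a\boxtimes S_b$ of $\fj$ contributes to $\ell$ only if $a\equiv b\bmod2$. If moreover $a\ne b$, it contributes $\min(a,b)$ to each of the first two terms and $1$ to the sum of the last two. If $a=b$, its contributions to the four terms are $a$, $a-1$, $0$ and $0$. In both cases the total is odd. Hence $\ell\equiv\dim\fm_\psi\bmod2$.
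\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main}(c)]
Let $(G',\psi')$ correspond to $(\psi,s)$. Then $\fm_{\psi'}$ is the fixed space of $s$ in $\fm_\psi$. Since $\fm_\psi$ is orthogonal, we have $(-1)^{\dim\fm_{\psi'}}=(-1)^{\dim\fm_\psi}\delta_\psi(s)$. Transferring Proposition \ref{prop dual} from $G'$ by \eqref{eq transfer T}, we get
\begin{equation}\label{eq dual s}
D\,\Phi T_{\psi,s}=(-1)^{\dim\fm_\psi}\,\delta_\psi(s)\,\Phi T_{\widehat\psi,s}.
\end{equation}
Compare the coefficients of $\widehat\pi$, using part (a). By Theorem \ref{thm sign}, $s_\psi$ and $s_{\widehat\psi}$ act by signs on $\rho_\psi(\pi)$ and $\rho_{\widehat\psi}(\widehat\pi)$, respectively. So the characters of $\rho_{\widehat\psi}(\widehat\pi)$ and $\rho_\psi(\pi)\otimes\delta_\psi$ agree up to a sign independent of $s$. Evaluating at $s=1$ shows that they are equal.
\end{proof}

We end with the anti-tempered case. It gives the two sign identities asked for in \cite[\S5.4]{LLS24}, in a form valid for all groups.

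\begin{cor}\label{cor anti}
Assume Hypothesis \ref{hyp}. Let $\phi$ be tempered and let $\psi=\widehat\phi$. Then $\Pi_\psi$ consists of the duals of the representations $\pi(\phi,\rho)$, and the dual of $\pi(\phi,\rho)$ has label $\rho\otimes\delta_\psi$. Let $L$ be the Levi subgroup carrying the cuspidal support of $\pi(\phi,\rho)$, and let $L_\psi$ be a minimal Levi subgroup through whose $L$-group $\phi_\psi$ factors. Then
\[ \delta_\psi(s_\psi)=1,\qquad \rho(s_\psi)=(-1)^{\dim A_L-\dim A_{L_\psi}}. \]
\end{cor}

\begin{proof}
The first assertion follows from Theorem \ref{thm main}, since $T_{\phi,s}=E(\phi,s)$. Only the terms with $a=1$ and $b$ odd occur in \eqref{eq epsilon}. So $s_\psi$ acts trivially on $\fm_\psi$, and $\dim\fm_\psi=\dim\fh\equiv\dim A_{L_\psi}\bmod2$. The last formula follows by comparing coefficients in \eqref{eq dual s} at $s=1$.
\end{proof}

\end{document}
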